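# Abelian Fréchet–Lie groups without one-parameter subgroups

Claude

*Autonomous unpublished manuscript*

**Abstract.** We answer four questions of Milnor (1982) negatively, using abelian Lie groups modelled on Fréchet spaces. Such a group need not have an exponential function. It need not be determined by its Lie algebra, even when it is contractible. Its continuous homomorphisms need not be smooth, and kernels of its smooth homomorphisms need not be Lie subgroups. All four failures occur for a single group law on $C^\infty(M)$. This law agrees with addition to infinite order at the origin, loses an arbitrarily small fraction of a derivative, and has no nontrivial one-parameter subgroup. Among Fréchet spaces that are reflexive or have the bounded approximation property, the Banach spaces are exactly those on which every Lie group is regular.

## 1. Introduction

Giordano [Gi] introduced the Fermat reals in order to do differential geometry on infinite-dimensional spaces with nilpotent infinitesimals. In particular, he integrates vector fields on mapping spaces for infinitesimal time [Gi, §13.2]. The basic question for such a programme is how far infinitesimal data determine local data. General vector fields on Fréchet spaces need not have integral curves, but for Lie groups a positive answer has long been hoped for.

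Milnor [M1, M2] asked the following about Lie groups modelled on complete locally convex spaces; see the surveys [Gl2, N].

- **Q1.** Does every Lie group have an exponential function? Is every Lie group regular?
- **Q2.** Are simply connected Lie groups with isomorphic Lie algebras isomorphic?
- **Q3.** Is every continuous homomorphism of Lie groups smooth?
- **Q4.** Is the kernel of a homomorphism always a Lie subgroup?

A Lie group *has an exponential function* if every tangent vector at the identity is the velocity of a smooth one-parameter subgroup. It is *regular* if every smooth curve in the Lie algebra is the logarithmic derivative of a curve in the group, with smooth dependence. Regular groups have exponential functions. Smoothness is meant in the sense of Bastiani and Milnor. On Fréchet spaces this agrees with the convenient [KM] and diffeological notions.

### Previous results

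All four answers are positive for Banach–Lie groups. Milnor answered Q2 positively for regular groups, and Q3 and Q4 for locally exponential groups. Glöckner [Gl1] proved that Hölder continuous homomorphisms are smooth. He also gave pathological examples with *incomplete* model spaces [Gl2, Gl3]. The 2026 monograph [GN] still lists Q1 as a fundamental open problem.

In July 2026, Han and Saluta [HS] constructed a non-regular Lie group $H$ modelled on $\mathbb C^{(\mathbb N)}$, and showed that $C^\infty(S^1,H)\rtimes\mathbb R$ has no exponential function. These groups are non-abelian and their model spaces are not metrizable. The proof uses the fact that bounded subsets of $\mathbb C^{(\mathbb N)}$ are finite-dimensional, which fails in every infinite-dimensional Fréchet space.

A connected abelian Lie group with complete model space $E$ is regular if and only if it is a quotient of $E$ by a discrete subgroup [MT, Gl2]. A remark in [HS, §2] reads this characterization as saying that all such groups are regular. Theorem 1 shows that they are not.

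To my knowledge, Q1 was open for Fréchet groups and for abelian groups, and Q2–Q4 were open for complete model spaces.

### New results

**Theorem 1.** *There is an abelian Lie group $G_0$, with underlying manifold $\mathbb R^{\mathbb N}$, that is isomorphic as a topological group to $c_0\times\mathbb R^{\mathbb N}$. It has no exponential function, and it has a continuous homomorphism to $\mathbb R$ that is not smooth.*

Say that a Fréchet space $E$ satisfies **(BD)** if its topology is given by norms $p_0\le p_1\le\cdots$ whose dual norms $p_a^*$ are pairwise inequivalent on the space $Y$ of $p_0$-continuous linear functionals. This condition comes from Bellenot and Dubinsky [BD]. It holds for $C^\infty(M)$ with the Sobolev norms, where $M$ is a closed manifold of positive dimension.

**Theorem 2.** *Let $E$ satisfy (BD). There is a smooth commutative group law $\oplus$ on $E$, with neutral element $0$, such that the Lie group $G=(E,\oplus)$ has the following properties.*

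(a) *The map $(x,y)\mapsto (x\oplus y)-x-y$ vanishes to infinite order at $(0,0)$.*

(b) *$G$ has no exponential function. If $E$ is separable, then every continuous homomorphism $\mathbb R\to G$ is trivial, and no nonzero invariant vector field has an integral curve on any interval of positive length.*

(c) *Some continuous homomorphism $G\to\mathbb R$ is not smooth.*

(d) *Some smooth homomorphism from $G$ to a Fréchet space has a kernel that is not discrete and contains no nonconstant continuous path. This kernel is therefore not a submanifold.*

(e) *For $E=C^\infty(M)$, the law can be chosen so that the group operations extend to smooth maps $H^a\times H^a\to H^b$ and $H^a\to H^b$ of Sobolev spaces, for all real $a>b\ge0$.*

The groups $G$ and $(E,+)$ are contractible and have the same abelian Lie algebra. By (b) they are not isomorphic. So $G$ answers all of Q1–Q4 negatively.

The loss of derivatives in (e) cannot be removed. Without it, each $H^a$ would be a Banach–Lie group, and Picard's theorem would give one-parameter subgroups lying in every $H^a$.

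**Theorem 3.** *Let $E$ be a Fréchet space that is reflexive or has the bounded approximation property; for example, let $E$ be nuclear or have a basis. The following are equivalent.*

1. *$E$ is normable.*
2. *Every Lie group modelled on $E$ is regular.*
3. *Every abelian Lie group modelled on $E$ has an exponential function.*
4. *Simply connected Lie groups modelled on $E$ with isomorphic Lie algebras are isomorphic.*
5. *Every continuous homomorphism from a Lie group modelled on $E$ to $\mathbb R$ is smooth.*

## 2. Proof of Theorem 1

Call a real function on a sequence space *finitary* if, near each point, it is a smooth function of finitely many coordinates. A map into $\mathbb R^{\mathbb N}$ with finitary components is smooth. We construct a homeomorphism
$$\Theta:c_0\times\mathbb R^{\mathbb N}\to\mathbb R^{\mathbb N}\times\mathbb R^{\mathbb N}$$
such that $\Theta$ and $\Theta^{-1}$ have finitary components. The existence of some homeomorphism is a case of the Anderson–Kadec theorem, and finitary functions on $c_0$ go back to Kuiper's smooth norm.

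Fix a smooth nondecreasing function $\theta$ with $\theta=0$ on $(-\infty,\frac12]$, $\theta<1$ on $(-\infty,1)$, and $\theta=1$ on $[1,\infty)$. On the open set $\{|w|<1\text{ or }t>0\}\subset\mathbb R^2$, put
$$b(w,t)=\frac{\theta(|w|)\,\theta(1-t)}{1-\theta(|w|)\,\theta(1-t)}.$$
This smooth function vanishes for $|w|\le\frac12$. It is nondecreasing in $|w|$, nonincreasing in $t$, and tends to $\infty$ at the boundary of its domain.

Let
$$\Omega=\{(w,t)\in\mathbb R^{\mathbb N}\times\mathbb R^{\mathbb N}:\ |w_j|<1/k\ \text{ whenever } j\ge k \text{ and } j\ge t_k\}.$$
A point of $\Omega$ is a sequence $w\in c_0$ together with a modulus of convergence $t$. On $\Omega$ define $b_{jk}=b(kw_j,\,t_k-j)$ for $j\ge k$, and
$$u_j=w_j\Big(1+\sum_{k\le j}b_{jk}\Big),\qquad z_k=t_k-\sum_{j\ge k}b_{jk}.$$
The last sum is finite, because $b_{jk}=0$ when $|w_j|\le 1/(2k)$.

**The coordinates $(u,t)$.** Fix $t$. The admissible values of $w_j$ form the interval $(-1/k,1/k)$, where $k\le j$ is the largest index with $t_k\le j$. If there is no such index, they form $\mathbb R$. On this interval $\partial u_j/\partial w_j\ge1$, and $|u_j|\to\infty$ at the ends.

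Hence $(w,t)\mapsto(u,t)$ is a bijection $\Omega\to\mathbb R^{\mathbb N}\times\mathbb R^{\mathbb N}$. By the finite-dimensional inverse function theorem, $w_j$ is a smooth function of $(u_j,t_1,\dots,t_j)$.

Near any given $(u,t)$ the coordinate $t_k$ is bounded. So there is a $J$ such that $|w_j|<1/k$ for all $j>J$ throughout a neighbourhood. Since $k$ is arbitrary, $(u,t)\mapsto w$ is continuous into $c_0$. The sum defining $z_k$ is therefore locally finite, and $z_k$ is a finitary function of $(u,t)$.

**The coordinates $(w,z)$.** Fix $w\in c_0$. The admissible values of $t_k$ form the ray $(j,\infty)$, where $j\ge k$ is the largest index with $|w_j|\ge1/k$. If there is no such index, they form $\mathbb R$. On this set $\partial z_k/\partial t_k\ge1$, and $z_k\to-\infty$ at the left end.

Hence $(w,t)\mapsto(w,z)$ is a bijection $\Omega\to c_0\times\mathbb R^{\mathbb N}$. For fixed $k$, the open sets $\{\sup_{j>J}|w_j|<1/(2k)\}$, $J\ge k$, cover $c_0$. On such a set, the inverse function theorem shows that $t_k$ is a smooth function of $(z_k,w_k,\dots,w_J)$. So all $t_k$, and hence all $u_j$, are finitary functions of $(w,z)$.

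**The group.** Put $\Theta(w,z)=(u,t)$, and transport the addition of $c_0\times\mathbb R^{\mathbb N}$ by $\Theta$. The map $(x,y)\mapsto\Theta(\Theta^{-1}x-\Theta^{-1}y)$ is a composite of continuous maps with finitary components, so it is smooth. This gives a Lie group $G_0$ on $\mathbb R^{\mathbb N}\times\mathbb R^{\mathbb N}\cong\mathbb R^{\mathbb N}$, with identity $(0,0)$.

Each $w_j:G_0\to\mathbb R$ is a smooth homomorphism, and $w_j=u_j$ when $|u_j|\le1/(2j)$. If a smooth one-parameter subgroup $\gamma$ has velocity $(v,0)$, then $w_j(\gamma(1))=v_j$ for all $j$, so $v\in c_0$. Hence $((1,1,\dots),0)$ is not such a velocity.

Finally, $\chi=\sum_j2^{-j}w_j$ is a continuous homomorphism. Consider the ray $u_j=2^js$, $t=0$, $s>0$. On it, every term of $\chi$ is positive, and each term equals $s$ when $s$ is small enough. Thus $\chi/s\to\infty$ as $s\downarrow0$, and $\chi$ is not smooth. ∎

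## 3. Preliminaries for Theorem 2

We treat two settings together.

- In general, the norms $p_a$ are indexed by $a\in\{0,1,2,\dots\}$. We put $\delta_N=1$ and write $a\succ b$ for $a\ge b+2$.
- For (e), $p_a(x)=\|(1+\Delta)^{a/2}x\|_{L^2}$ for real $a\ge0$. We put $\delta_N=1/N$ and write $a\succ b$ for $a>b$.

In both settings the dual norms are pairwise inequivalent on $Y$. In both, $a\succ b$ implies $a\ge b+2\delta_N$ for all large $N$.

A *projection* will always mean a $p_0$-continuous linear projection of $E$ of finite rank.

**Lemma 4.** *Let $\Pi$ be a projection, let $\alpha<\beta$ be indices, and let $d\ge1$ and $\varepsilon>0$. There are a linear map $A:\mathbb R^d\to E$ and a $p_0$-continuous linear map $B:E\to\mathbb R^d$ such that*
$$BA=\mathrm{id},\quad \Pi A=0,\quad B\Pi=0,\quad p_\alpha(Au)\le\varepsilon|u|,\quad |Bx|\le\varepsilon\, p_\beta(x).$$

*Proof.* First let $d=1$. Choose $C>1$ with $p_\beta(\Pi x)\le(C-1)p_0(x)$. Then $1-\Pi$ has norm at most $C$ for both $p_\alpha$ and $p_\beta$.

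By inequivalence, there is $\varphi\in Y$ with $p_\alpha^*(\varphi)=2$ and $p_\beta^*(\varphi)\le\min(1/(2C),\,\varepsilon^2/C^2)$. Choose $x$ with $p_\alpha(x)\le1$ and $\varphi(x)\ge\frac32$. Then $y=x-\Pi x$ satisfies $p_\alpha(y)\le C$ and $\varphi(y)\ge1$. Take
$$Au=\frac{\varepsilon u}{C}\,y,\qquad B=\frac{C}{\varepsilon\,\varphi(y)}\,\varphi\circ(1-\Pi).$$

For general $d$, repeat this $d$ times with $\varepsilon/d$, each time replacing $\Pi$ by the projection $\Pi+AB$. ∎

For a subset $X$ of a vector space, let $\Sigma_nX$ be the set of signed sums $\pm x_1\pm\dots\pm x_m$ with $0\le m\le n$ and $x_j\in X$. Write $[0,w]=\{tw:0\le t\le1\}$.

**Lemma 5.** *Let $W$ be a finite-dimensional vector space, let $Z\subset W$ be closed with $0\in Z$, and let $n\ge1$. There is a smooth map $g:W\to\mathbb R^d$, for some $d$, that vanishes to infinite order on $Z$ and satisfies*
$$[0,(w,u)]\subset\Sigma_n(\operatorname{graph}g)\ \Longrightarrow\ [0,w]\subset\Sigma_nZ .$$

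*Proof.* Take a smooth function $\rho$ whose zero set is $Z$ and which vanishes to infinite order there (Whitney). Let $g$ be $\rho$ times the vector of all monomials of degree less than $2n$. By Lagrange interpolation, the values of $g$ at any $2n$ or fewer distinct points outside $Z$ are linearly independent.

Let $(w',u')$ be a point of the segment. Then $(w',u')/(n+1)$ is also on the segment, so
$$(w',u')=\sum_x m_x\,(x,g(x))=(n+1)\sum_x m'_x\,(x,g(x)),$$
with integers satisfying $\sum|m_x|\le n$ and $\sum|m'_x|\le n$. Comparing second components gives $m_x=(n+1)m'_x$ for $x\notin Z$. Since $|m_x|\le n$, these $m_x$ vanish. Hence $w'\in\Sigma_nZ$. ∎

## 4. The construction

We bend addition by infinitely many finite-rank shears, arranged in finite blocks. Each shear is tiny in the weak norms. On balls of the strong norms it is switched off, because it vanishes on a difference set produced by the preceding step. This keeps the group law smooth. By Lemma 5, however, a straight segment cannot stay in the sets on which the shears are switched off.

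### Fixed data

Choose linearly independent $e,f\in E$ and a projection $\Pi_0$ onto $W_0=\operatorname{span}(e,f)$. Let $\ell_*$ be the linear functional with $\ell_*\Pi_0=\ell_*$, $\ell_*(e)=0$ and $\ell_*(f)=1$.

If $E$ is separable, choose $\psi_1,\psi_2,\ldots\in Y$ that separate points. Otherwise put all $\psi_i=0$.

Fix a smooth nondecreasing function $\sigma:\mathbb R\to[-2,2]$ with $\sigma(t)=t$ for $|t|\le1$.

Divide the steps $i=1,2,\dots$ into consecutive *blocks* $N=1,2,\dots$, where block $N$ has $D_N=N/\delta_N$ steps. Let $m_N$ be the number of steps before block $N$. For $i=m_N+r$ with $1\le r\le D_N$, put
$$\alpha_i=N-r\delta_N,\qquad \beta_i=\alpha_i+\delta_N,\qquad n_i=2^{D_N-r},\qquad \kappa_i=2^{-N}6^{\,r-D_N-1},$$
and $\sigma_i(t)=\kappa_i\,\sigma(t/\kappa_i)$.

### What each step produces

Step $i$ produces a smooth map $g_i:W_{i-1}\to\mathbb R^{d_i}$ with $g_i(0)=0$, linear maps $A_i:\mathbb R^{d_i}\to E$ and $B_i:E\to\mathbb R^{d_i}$, and a projection $\Pi_i$ with range $W_i$. They satisfy
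$$\begin{gathered}\Pi_l\Pi_i=\Pi_i\Pi_l=\Pi_l\ \text{ and }\ \Pi_iA_l=A_l\quad(l\le i),\qquad \Pi_iA_l=0\quad(l>i),\\ B_iA_i=\mathrm{id},\qquad B_i\Pi_{i-1}=0,\qquad B_i\Pi_i=B_i,\qquad \psi_i\Pi_i=\psi_i.\end{gathered}\tag{1}$$

From these we define smooth maps $\xi_i:E\to W_i$ and linear maps $T_i:E\to W_{i-1}\times\mathbb R^{d_i}$ by
$$\xi_i(x)=\Pi_ix+\sum_{l=1}^iA_l\,g_l(\xi_{l-1}(x)),\qquad T_iw=(\Pi_{i-1}w,\ B_iw).$$
In particular $\xi_0=\Pi_0$. By (1) we have $\xi_i\circ\Pi_i=\xi_i$, $T_i\Pi_i=T_i$, and
$$T_i\,\xi_i(x)=\big(\xi_{i-1}(x),\ B_ix+g_i(\xi_{i-1}(x))\big).\tag{2}$$

### What each step needs

Step $i$ of block $N$ takes as input a closed set $Z_i\subset W_{i-1}$ and a linear functional $\ell_i$ on $W_{i-1}$ such that:

- **(I1)** $Z_i$ contains $0,\tau_1e,\dots,\tau_Ne$;
- **(I2)** $[0,w]\subset\Sigma_{n_i}Z_i$ implies $q_N(w)<1$;
- **(I3)** $|\ell_i|\le\kappa_i$ on $Z_i$.

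The seminorm $q_N$ and the number $\tau_N$ are chosen at the start of block $N$, as follows.

### Starting block $N$

Put
$$q_N(w)=N\max_{0\le l\le m_N}p_0(\Pi_lw).$$
Choose $\tau_N\in(0,1]$ so small that the point
$$x_N=\tau_Ne-\sum_{l=1}^{m_N}A_l\,g_l(\tau_Ne)\tag{3}$$
satisfies $p_N(x_N)\le1/N$.

For $i=m_N+1$, put $Z_i=\{0,\tau_1e,\dots,\tau_Ne\}$ and $\ell_i=\ell_*|_{W_{i-1}}$. Conditions (I1) and (I3) are clear. Condition (I2) holds because $\Sigma_{n_i}Z_i$ is finite.

### Step $i$ of block $N$

**(i) The map $g_i$.** Apply Lemma 5 to $Z_i$ and $n_i$. Append $\ell_i-\sigma_i\circ\ell_i$ as a last component, and call the resulting map $g_i$. By (I3), $g_i$ vanishes on $Z_i$. It vanishes to infinite order at $0$. The implication in Lemma 5 still holds for $g_i$, as one sees by forgetting the last component.

**(ii) The set $C_i$.** Choose a compact set $K_i\subset W_{i-1}$ containing $[0,e]$ and $\xi_{i-1}(\{p_0\le i\})$. This is possible because $\xi_{i-1}$ factors through $\Pi_{i-1}$. For $\eta\ge0$ let
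$$C^\eta=\{(w,u):w\in K_i,\ |u-g_i(w)|\le\eta\}.$$
We claim that, for all small $\eta\ge0$,
$$[0,(w,u)]\subset\Sigma_{n_i}C^\eta\ \Longrightarrow\ q_N(w)<1.\tag{4}$$

For $\eta=0$ this follows from Lemma 5 and (I2). The set $\Sigma_{n_i}C^\eta$ lies within distance $n_i\eta$ of the compact set $\Sigma_{n_i}C^0$. So counterexamples with $\eta\to0$ would have a subsequence converging to a counterexample with $\eta=0$. This proves the claim.

Fix $\eta_i\in(0,\kappa_i]$ for which (4) holds, and put $C_i=C^{\eta_i}$. Define $\lambda_i(w,u)=\ell_i(w)-u_{\rm last}$, where $u_{\rm last}$ is the last coordinate of $u$. On the graph of $g_i$ we have $\lambda_i=\sigma_i(\ell_i(w))$. Hence
$$|\lambda_i|\le3\kappa_i\quad\text{on }C_i.\tag{5}$$

**(iii) The maps $A_i$ and $B_i$.** Put
$$F_i(x,y)=g_i\big(\xi_{i-1}(x)-\xi_{i-1}(y)\big).$$
This is a smooth function of $(\Pi_{i-1}x,\Pi_{i-1}y)$. So there is $M_i\ge1$ that bounds $F_i$ and its derivatives of order at most $i$, measured with respect to $p_0$, on the set $\{p_0(x),p_0(y)\le i\}$.

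By Lemma 4, applied to $\Pi_{i-1}$, choose $A_i$ and $B_i$ with
$$p_{\alpha_i}(A_iu)\le\frac{2^{-i}}{M_i}\,|u|,\qquad |B_ix|\le\frac{\eta_i}{i}\,p_{\beta_i}(x).\tag{6}$$

**(iv) The projection $\Pi_i$.** Let $\Pi'=\Pi_{i-1}+A_iB_i$. If $\psi_i$ vanishes on $\ker\Pi'$, put $\Pi_i=\Pi'$. Otherwise choose $y\in\ker\Pi'$ with $\psi_i(y)=1$, and put
$$\Pi_ix=\Pi'x+\psi_i(x-\Pi'x)\,y.$$
In both cases (1) holds. From (2), (6) and the choice of $K_i$ we obtain the key property
$$p_{\beta_i}(x)\le i\ \Longrightarrow\ T_i\,\xi_i(x)\in C_i.\tag{7}$$

**(v) The next input.** If $i$ is not the last step of its block, put
$$Z_{i+1}=\{w\in W_i:\ T_iw\in C_i-C_i\},\qquad \ell_{i+1}=\lambda_i\circ T_i|_{W_i}.$$
The set $Z_{i+1}$ is closed, and the three conditions hold:

- (I1) holds because $0$ and $T_i(\tau_je)=(\tau_je,0)$ lie in $C_i$ for $j\le N$.
- (I2) follows from (4), because $T_i$ maps $\Sigma_{n_{i+1}}Z_{i+1}$ into $\Sigma_{2n_{i+1}}C_i=\Sigma_{n_i}C_i$, and $q_N\circ\Pi_{i-1}=q_N$.
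- (I3) follows from (5), because $\kappa_{i+1}=6\kappa_i$.

This completes the recursion.

## 5. The Lie group

**Proposition 6.** *The series $S(x,y)=\sum_{i\ge1}A_iF_i(x,y)$ defines a smooth map $E\times E\to E$ that vanishes to infinite order at $(0,0)$. In the Sobolev setting, $S$ extends to a smooth map $H^a\times H^a\to H^b$ for all $a>b\ge0$.*

*Proof.* Fix indices $a\succ b$, a radius $R$ and an order $k$. Let $U=\{(x,y):p_a(x),p_a(y)<R\}$. For all but finitely many steps $i$, with $N$ the block of $i$, we have
$$i-1\ge\max(R,k),\qquad N-\delta_N\ge b,\qquad b+2\delta_N\le a.$$
For such an $i$ there are two cases.

*Case $\alpha_i\ge b$.* By (6), the term $A_iF_i$ and its derivatives of order at most $k$ are bounded by $2^{-i}$ on $U$, measured from $p_a$ to $p_b$.

*Case $\alpha_i<b$.* The first step of block $N$ has $\alpha=N-\delta_N\ge b$, so $i$ is not the first step. Hence $\beta_{i-1}=\alpha_i+2\delta_N<a$. For $(x,y)\in U$, property (7) puts both $T_{i-1}\xi_{i-1}(x)$ and $T_{i-1}\xi_{i-1}(y)$ in $C_{i-1}$. Therefore $\xi_{i-1}(x)-\xi_{i-1}(y)\in Z_i$. So $F_i$ vanishes identically on the open set $U$.

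Thus, for each $b$, the series and all its termwise derivatives converge in $p_b$, uniformly on $p_a$-balls. Since $E$ is complete, $S$ is defined and smooth, and it can be differentiated term by term. Every $F_i$ vanishes to infinite order at $(0,0)$, so $S$ does too.

In the Sobolev setting, each $F_i$ extends smoothly to $L^2\times L^2$. By density, both cases remain valid on balls of $H^a$. ∎

Define smooth maps
$$L(x)=x+S(x,0),\qquad x\ominus y=L(x)-L(y)-S(x,y).$$
By (1),
$$\Pi_i\,L(x)=\xi_i(x)\qquad\text{for all }i.\tag{8}$$

**Proposition 7.** *The map $L$ is injective, and $L(x\ominus y)=L(x)-L(y)$.*

*Proof.* By (8), $L(x)$ determines every $\xi_i(x)$. It therefore determines $S(x,0)$, and hence $x$.

Let $z=x\ominus y$. By (1) and (8),
$$\Pi_iz=\xi_i(x)-\xi_i(y)-\sum_{l\le i}A_l\,g_l\big(\xi_{l-1}(x)-\xi_{l-1}(y)\big).$$
By the definition of $\xi_i$ and induction on $i$, this gives $\xi_i(z)=\xi_i(x)-\xi_i(y)$ for all $i$. Hence $S(z,0)=S(x,y)$, and
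$$L(z)=z+S(x,y)=L(x)-L(y).\qquad∎$$

So $L$ is a bijection from $E$ onto a subgroup of $(E,+)$. Pulling back the group structure gives an abelian group $G=(E,\oplus)$ with neutral element $0$ and subtraction $\ominus$. Inversion is $y\mapsto0\ominus y$, and $x\oplus y=x\ominus(0\ominus y)$. Both are smooth, so $G$ is a Lie group. The map $L:G\to(E,+)$ is an injective smooth homomorphism with $dL(0)=\mathrm{id}$.

Parts (a) and (e) of Theorem 2 now follow from Proposition 6. For $\oplus$ in part (e), pass through an exponent between $b$ and $a$.

## 6. Proof of Theorem 2 (b)–(d)

At the last step $i$ of block $N$ we have $\beta_i=\delta_N\le1$, $n_i=1$ and $3\kappa_i\le2^{-N}$. So, by (7) and (8),
$$p_1(x)\le i\ \Longrightarrow\ T_i\,L(x)\in C_i\qquad(i\text{ the last step of a block}).\tag{9}$$

**Proposition 8.** *If $X\subset G$ is compact and $L(X)\supset[0,v]$, then $\Pi_lv=0$ for all $l$. If $E$ is separable, then $v=0$.*

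*Proof.* Let $i$ be the last step of block $N$. For large $N$ we have $p_1\le i$ on $X$, so (9) gives $[0,T_iv]\subset C_i$. By (4), $q_N(v)=q_N(\Pi_{i-1}v)<1$. This says that $p_0(\Pi_lv)<1/N$ for all $l\le m_N$. Letting $N\to\infty$ gives $\Pi_lv=0$ for all $l$.

In the separable case, $\psi_l(v)=\psi_l(\Pi_lv)=0$ for all $l$, so $v=0$. ∎

**Proof of (b).** Let $\gamma:[0,c]\to G$, with $c>0$, be an integral curve of the invariant vector field whose value at $0$ is $v$. After a translation we may assume $\gamma(0)=0$. Since $L$ is a homomorphism with $dL(0)=\mathrm{id}$, we have $(L\circ\gamma)'=v$. So $L(\gamma([0,c]))=[0,cv]$.

By Proposition 8 this is impossible for $v=e$, because $\Pi_0e=e$. Hence $G$ has no exponential function. If $E$ is separable, it is impossible for every $v\ne0$.

If $\gamma:\mathbb R\to G$ is a continuous homomorphism, then $L(\gamma(t))=tv$ for some $v$. In the separable case Proposition 8 gives $v=0$. Since $L$ is injective, $\gamma$ is trivial.

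**Proof of (c).** Let $i$ be the last step of block $N$, and put $\chi_N=\lambda_i\circ T_i\circ L$. This is a continuous homomorphism $G\to\mathbb R$. By (9) and (5), $|\chi_N|\le2^{-N}$ on $\{p_1\le i\}$. So $\chi=\sum_N\chi_N$ converges uniformly on $p_1$-balls, and is a continuous homomorphism.

Take $x=tf$. Then $B_ix=0$ for every $i$. By (2) and the choice of the last component of $g_i$,
$$\lambda_i\big(T_i\,\xi_i(x)\big)=\sigma_i\big(\ell_i(\xi_{i-1}(x))\big).$$
Within a block, the left side equals $\ell_{i+1}(\xi_i(x))$. At the last step it equals $\chi_N(x)$. At the first step, $\ell_i(\xi_{i-1}(x))=\ell_*(\Pi_0x)=t$.

Thus $\chi_N(tf)$ is the composite of the functions $\sigma_i$ of block $N$, evaluated at $t$. It is nonnegative for $t\ge0$, and it equals $t$ for small $t$. Hence $\chi(tf)/t\to\infty$ as $t\downarrow0$, and $\chi$ is not smooth.

**Proof of (d).** Let $H=L^{-1}(\mathbb Re)$. This is the kernel of the smooth homomorphism $G\to E/\mathbb Re$ induced by $L$.

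By (I1), $g_i(\tau_Ne)=0$ for all $i>m_N$. So the point $x_N$ of (3) satisfies
$$\Pi_ix_N=\tau_Ne-\sum_{l\le i}A_l\,g_l(\tau_Ne)\qquad\text{for every }i.$$
By induction, $\xi_i(x_N)=\tau_Ne$ for all $i$, and hence $L(x_N)=\tau_Ne$. Thus $0\ne x_N\in H$, and $x_N\to0$ by the choice of $\tau_N$. So $H$ is not discrete.

Suppose that $H$ contains a nonconstant continuous path. After a translation we may assume that it starts at $0$. Its image under the injective map $L$ then contains $[0,ce]$ for some $c\ne0$. This contradicts Proposition 8, and the proof of Theorem 2 is complete. ∎

## 7. Proof of Theorem 3

The next lemma is essentially known; compare [BD]. We include a proof.

**Lemma 9.** *Let $E$ be a non-normable Fréchet space with a continuous norm. If $E$ is reflexive or has the bounded approximation property, then $E$ satisfies (BD).*

*Proof.* Let $p_0\le p_1\le\cdots$ be norms defining the topology, with closed unit balls $U_k$. Suppose that (BD) fails. Then, for each $k$, the dual norms $p_j^*$ with $j$ large are all equivalent on the $p_k$-continuous functionals. After passing to a subsequence of the norms, we have $p_{k+1}^*\le c_k\,p_{k+2}^*$ on these functionals, for some constants $c_k$. By Hahn–Banach, $U_{k+1}$ lies in the $p_k$-closure of $c_kU_{k+2}$.

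Fix $m$, and put $R_m=1$ and $R_{k+1}=c_kR_k$. Let $y_m\in U_{m+1}$ and $0<\varepsilon<1$. For $k\ge m$, choose successively $y_{k+1}\in R_{k+1}U_{k+2}$ with $p_k(y_{k+1}-y_k)\le2^{-k-1}\varepsilon$.

The sequence $(y_k)$ converges to some $y$ with $p_m(y-y_m)\le\varepsilon$ and $p_k(y)\le R_k+1$ for all $k\ge m$. Hence $U_{m+1}$ lies in the $p_m$-closure of the bounded closed convex set
$$Q=\{y:\ p_k(y)\le R_k+1\text{ for all }k\ge m\}.$$

If $E$ is reflexive, then $Q$ is weakly compact, and hence $p_m$-closed. So $U_{m+1}\subset Q$.

If $E$ has the bounded approximation property, take an equicontinuous net of finite-rank operators $P_\nu$ converging pointwise to the identity. Choose $m$ such that all the seminorms $p_0\circ P_\nu$ are $p_m$-continuous. Since $p_0$ is a norm and $P_\nu$ has finite rank, $P_\nu:(E,p_m)\to E$ is continuous. So every $P_\nu U_{m+1}$ lies in the closure of the bounded set $\bigcup_\nu P_\nu Q$. Passing to the limit, so does $U_{m+1}$.

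In both cases $U_{m+1}$ is bounded. Then $E$ is normable, a contradiction. ∎

*Proof of Theorem 3.* Statement 1 implies statements 2–5 by classical Banach–Lie theory.

Suppose that $E$ is not normable. If $E$ has a continuous norm, then Lemma 9 applies, and we let $G$ be the group of Theorem 2. If $E$ has no continuous norm, then it contains a subspace isomorphic to $\mathbb R^{\mathbb N}$, by a theorem of Bessaga and Pełczyński [BP]. Extending the coordinate functionals by Hahn–Banach shows that this subspace is complemented. So $E\cong\mathbb R^{\mathbb N}\times F$, and we let $G=G_0\times(F,+)$, with $G_0$ from Theorem 1.

In both cases $G$ is a contractible abelian Lie group modelled on $E$. It has no exponential function, so it is neither regular nor isomorphic to $(E,+)$. It also has a continuous homomorphism to $\mathbb R$ that is not smooth. Hence statements 2–5 all fail. ∎

## 8. Consequence for nilpotent infinitesimals

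Let ${}^\bullet\mathbb R=\mathbb R\oplus D_\infty$ be the ring of Fermat reals, where $D_\infty$ is its ideal of nilpotent elements. Smooth maps of Fréchet spaces extend to the spaces $E\otimes{}^\bullet\mathbb R$ by Taylor's formula, which is a finite sum there. In finite dimensions this is the extension used in [Gi].

Let $G$ be the group of Theorem 2 on $E=C^\infty(M)$. By part (a), the extension of $\oplus$ to the infinitesimal points $E\otimes D_\infty$ is exactly ordinary addition. For $x,v\in E$, the curve $\gamma(t)=x\oplus tv$, $t\in D_\infty$, therefore satisfies
$$\gamma(0)=x,\qquad \gamma(t+h)=\gamma(t)\oplus hv\qquad(t,h\in D_\infty).$$
For $h^2=0$, this is the equation of [Gi, §13.2] for an infinitesimal integral curve of the invariant vector field determined by $v$.

So every invariant vector field on $G$ has an infinitesimal flow of all orders, while by (b) no nonzero one has a local integral curve. The same argument applies with any Weil algebra in place of ${}^\bullet\mathbb R$. Hence the infinitesimal neighbourhood of the identity does not determine the local group, even for commutative group laws on $C^\infty(S^1)$.

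**What is not settled here.** Our group laws are smooth but not analytic, and we do not address analytic Fréchet–Lie groups. The constructions cover every non-normable Fréchet space except those that have a continuous norm and fail (BD). By Lemma 9, such a space is non-reflexive and lacks the bounded approximation property.
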